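\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newcommand{\UH}{\mathbb H}
\newcommand{\oH}{\overline{\mathbb H}}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbf E}
\newcommand{\Prob}{\mathbf P}
\newcommand{\F}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\Step}[2]{\medskip\noindent{\bf Step #1.} {\it #2}\smallskip}

\newtheorem{result}{Theorem}
\renewcommand{\theresult}{\Alph{result}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Loewner chains with rough driving functions]{Geometry of chordal Loewner chains with rough driving functions}
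\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Loewner equation turns a continuous real function into a family of simply connected domains. Regular functions produce slits, and Brownian motion produces SLE. We study driving functions rougher than Brownian motion. We prove that fractional Brownian motion of any Hurst index $H<1/2$ generates a curve, that this curve is space-filling, and that at all times the hull is nevertheless bounded by a curve of class $C^r$ for every $r<1/(2H)$. The exponent $1/(2H)$ is sharp. Existence and smoothness persist when an arbitrary continuous function is added to the driver, and the smoothness theorem holds for measure-driven chordal evolution families as well. At $H=1/2$ we show that any continuous function plus a large absolute multiple of Brownian motion generates a space-filling curve. Finally, almost every continuous driving function, in the sense of prevalence, generates a space-filling curve whose hulls all have $C^\infty$ boundary in the half-plane.
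\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Driving functions and curves}
Loewner introduced his differential equation in 1923 in order to encode a slit mapping by a single continuous function. The opposite direction, reading the geometry off the function, is much harder. It has been a central question of the theory since Schramm's discovery of SLE.

Let $\UH:=\{z:\Im z>0\}$ and $\oH:=\UH\cup\R$. Given a continuous {\it driving function} $\lambda:[0,+\infty)\to\R$, consider the chordal Loewner equation
\begin{equation}\label{LE}
\frac{\partial g_t(z)}{\partial t}=\frac1{g_t(z)-\lambda(t)},\qquad g_0(z)=z\in\UH.
\end{equation}
The {\it hull} $K_t$ is the set of $z\in\UH$ for which the lifetime of the solution is at most $t$. The function $f_t:=g_t^{-1}$ maps $\UH$ conformally onto $\Omega_t:=\UH\setminus K_t$. One says that $\lambda$ {\it generates a curve} $\gamma:[0,+\infty)\to\oH$ if $\gamma$ is continuous and each $\Omega_t$ is the unbounded component of $\UH\setminus\gamma([0,t])$. Not every $\lambda$ does so, and $\partial\Omega_t$ need not be locally connected; see \cite{MR} and the recent account \cite{PS}. The two basic positive results are the following.

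\begin{result}[\cite{MR,Lind1}]\label{TA}
If $|\lambda(t)-\lambda(s)|\le C|t-s|^{1/2}$ for small $|t-s|$, with $C<2\sqrt2$, then $\lambda$ generates a simple curve.
\end{result}

\begin{result}[\cite{RS,LSW}]\label{TB}
If $\lambda$ is $\sqrt{\kappa/2}$ times a standard Brownian motion, then almost surely $\lambda$ generates a curve, called ${\rm SLE}_\kappa$. This curve is space-filling if and only if $\kappa\ge8$.
\end{result}

The constants reflect the numerator $1$ in \eqref{LE}. Both theorems concern the H\"older exponent $1/2$, as do the space-filling examples of Lind and Rohde \cite{LR}. Little is known below this exponent. Lind \cite{Lind2} showed that certain rougher drivers give hulls tangent to the real line. Her simulation for a Weierstrass function of exponent less than $1/2$ suggests a space-filling curve, and she points out that even the existence of a curve is unknown there.

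The basic random example is fractional Brownian motion $B=B^H$ of Hurst index $H\in(0,1)$. This is the continuous centred Gaussian process with $B_0=0$ and $\E(B_t-B_s)^2=|t-s|^{2H}$. Fractional versions of SLE have been studied numerically in the physics literature, see e.g.\ \cite{GN}. Theorems \ref{TA} and \ref{TB} cover $H\ge1/2$. To our knowledge, the existence of a curve has not been proved for any $H<1/2$.

\subsection{Evolution families and noise}
After reversal of time, \eqref{LE} is a special case of the equation
\begin{equation}\label{EF}
\frac{dw}{dt}=\int_\R\frac{\mu_t(d\xi)}{\xi+X_t-w},\qquad w|_{t=s}=z\in\UH.
\end{equation}
Here $(\mu_t)_{0\le t\le T}$ is a measurable family of Borel probability measures on $\R$, and $X$ is a continuous real function. The solutions $\varphi_{s,t}(z)$, $0\le s\le t\le T$, are univalent self-maps of $\UH$ and form an {\it evolution family}: $\varphi_{v,t}\circ\varphi_{s,v}=\varphi_{s,t}$. These are the families of Goryainov and Ba \cite{GB}. Contreras, D\'\i az-Madrigal and Gumenyuk \cite{CDG} described the systems of domains behind them, and examined how local connectivity of the boundaries is tied to continuous extension of $\varphi_{s,t}$. We need two stronger boundary properties.

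\begin{definition}
The family $(\varphi_{s,t})$ is of {\it Jordan type} if $(s,t,z)\mapsto\varphi_{s,t}(z)$ extends continuously to $z\in\oH$ and each $\varphi_{s,t}$ is injective on $\oH$. For a non-integer $\beta>0$, it is {\it smooth of order $\beta$} if the functions $\log\varphi_{s,t}'$ extend to $\oH$ and are bounded in the H\"older space $C^\beta$ on every compact rectangle of $\oH$, uniformly in $s$ and $t$.
\end{definition}

We regard $(\mu_t)$ as given and $X$ as a noise. It is known that fractional noise can improve a differential equation. In the theory of Catellier and Gubinelli \cite{CG}, see also \cite{GG,HP,Le}, the vector field should have Besov regularity greater than $1-1/(2H)$. On the real line the Loewner field has regularity $-1$, so this condition reads $H<1/4$. Up to $H=1/2$, weak existence for equations whose drift is a measure on the line was proved in \cite{BG}. We do not use these results.

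\subsection{The problem and the main results}\mbox{}

\smallskip\noindent{\bf Problem.} {\it Describe the Loewner chains whose driving function is rougher than Brownian motion. In particular, does $B^H$ generate a curve for $H<1/2$, and how regular are the domains $\Omega_t$?}

\begin{definition}
We say that $\lambda$ {\it generates a Peano curve} $\gamma$ if $\gamma$ is continuous, $\gamma([0,t])=\overline{K_t}$ for all $t>0$, and $\gamma([s,t])$ has interior points whenever $s<t$.
\end{definition}

One might expect rougher drivers to give wilder domains. Our main result shows the opposite.

\begin{theorem}\label{main}
Let $0<H<1/2$ and $c>0$, let $\psi:[0,+\infty)\to\R$ be any continuous function, and put $\lambda:=\psi+cB^H$. Then almost surely the following assertions hold.
\begin{itemize}
\item[(i)] $\lambda$ generates a Peano curve $\gamma$.
\item[(ii)] For all $t\ge0$, the map $f_t$ extends to a homeomorphism of $\oH$ onto $\overline{\Omega_t}$ which has non-vanishing derivative and is of class $C^r$ for every $r<1/(2H)$. In particular, $\partial\Omega_t$ is a simple curve of class $C^r$.
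\item[(iii)] The area of $K_t$ equals $\pi\int_0^t|f_s'(\lambda(s))|^2\,ds$. On each bounded time interval, $|\gamma(t)-\gamma(s)|\le C\big(|\lambda(t)-\lambda(s)|+|t-s|^{1/2}\big)$ with a random constant $C$.
\end{itemize}
\end{theorem}

Thus fractional Brownian motion generates a curve for every $H\in(0,1)$. Peano curves whose initial segments fill smoothly bounded regions were first constructed, by quite different means, by Bochi and Milet \cite{BM}. The exponent in (ii) cannot be improved.

\begin{theorem}\label{sharp}
Let $0<H<1/2$, $c>0$ and $\lambda=cB^H$. Almost surely, for a residual set of times $t$, the curve $\partial\Omega_t$ is not of class $C^r$ for any $r>1/(2H)$.
\end{theorem}

At $H=1/2$ assertion (i) fails for small $c$ by Theorem \ref{TB}. For large $c$ it survives, again with no regularity assumption on $\psi$.

\begin{theorem}\label{brown}
There is an absolute constant $c_0$ with the following property. If $c\ge c_0$, $W$ is a standard Brownian motion and $\psi$ is any continuous function, then almost surely $\psi+cW$ generates a Peano curve and all the $\Omega_t$ are Jordan domains in the Riemann sphere.
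\end{theorem}

Theorems \ref{main} and \ref{brown} follow from a statement about arbitrary families \eqref{EF}.

\begin{theorem}\label{general}
Let $(\mu_t)_{0\le t\le T}$ be a non-random measurable family of Borel probability measures on $\R$.
\begin{itemize}
\item[(a)] If $X=cB^H$ with $0<H<1/2$ and $c>0$, then almost surely $(\varphi_{s,t})$ is smooth of every order $\beta<1/(2H)-1$.
\item[(b)] If $X=cW$ with $c\ge c_0$, then almost surely $(\varphi_{s,t})$ is of Jordan type.
\end{itemize}
\end{theorem}

Since $\psi$ is arbitrary, we can also say what a typical driving function does. Following \cite{HSY}, a subset of a Banach space is {\it prevalent} if it contains a Borel set all of whose translates have full measure for some fixed compactly supported probability measure.

\begin{corollary}\label{prev}
The driving functions that generate a Peano curve and for which every $\partial\Omega_t$ is a $C^\infty$ curve form a prevalent subset of $C[0,T]$. For $0<\theta<1/2$ the same holds in the H\"older space $C^\theta[0,T]$, with $C^1$ in place of $C^\infty$.
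\end{corollary}

For $\theta>1/2$, by contrast, every element of $C^\theta[0,T]$ generates a slit. We do not determine the best $c_0$, and our results do not decide the case of the unperturbed Weierstrass function.

The proof of Theorem \ref{general}(a) combines two facts. Since the Loewner field is holomorphic, the conditional mean of $(X_t-w)^{-2}$ given the past up to time $s$ is $O((t-s)^{-2H})$ uniformly in $w\in\UH$. This is integrable exactly when $H<1/2$. Secondly, the equation itself bounds the integral of the squared inverse distance from a trajectory to the driver by a logarithm.

Conditioning on the past with the trajectory frozen is a device familiar from the work of Davie \cite{Davie} and L\^e \cite{Le}. In part (b) we use the It\^o--Tanaka trick of \cite{FGP}. The passage from derivative bounds on a grid to a curve follows \cite{RS}, and deducing prevalence from Gaussian perturbations is an idea of \cite{GG}.

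Section \ref{S2} is deterministic and reduces Theorems \ref{main} and \ref{brown} to Theorem \ref{general}. Section \ref{S3} contains the key estimate. The two parts of Theorem \ref{general} are proved in Sections \ref{S4} and \ref{S5}, Theorem \ref{sharp} in Section \ref{S6}, and Corollary \ref{prev} in Section \ref{S7}.

\section{Evolution families versus Peano curves}\label{S2}

Primes and $D$ denote derivatives in $z$, and a dot denotes the derivative in time. Put
$$G_k(w,t):=\int\frac{\mu_t(d\xi)}{(\xi+X_t-w)^k},\qquad\text{so that}\quad \partial_wG_k=kG_{k+1}.$$
For a trajectory $h_t:=\varphi_{s,t}(z)$ with $y:=\Im z$, write
$$\rho_t:=\int\frac{\mu_t(d\xi)}{|\xi+X_t-h_t|^2}.$$
By \eqref{EF}, the time derivative of $\log\Im h_t$ equals $\rho_t\le(\Im h_t)^{-2}$. Hence $y^2\le(\Im h_t)^2\le y^2+2T$ and
\begin{equation}\label{clock}
\int_s^T\rho_t\,dt\le L(y):=1+\tfrac12\log(1+2T/y^2).
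\end{equation}
Moreover, for $k\ge2$ and $R\ge0$,
\begin{equation}\label{triv}
|\dot h_t|\le\sqrt{\rho_t}\le1/y,\qquad |G_k(h_t+iR,t)|\le(y+R)^{2-k}\rho_t.
\end{equation}
The function
$$\ell_{s,t}(z_1,z_2):=\int_s^t\!\!\int\frac{\mu_v(d\xi)\,dv}{(\xi+X_v-\varphi_{s,v}(z_1))(\xi+X_v-\varphi_{s,v}(z_2))}$$
is a holomorphic logarithm of $(\varphi_{s,t}(z_1)-\varphi_{s,t}(z_2))/(z_1-z_2)$. In particular,
\begin{equation}\label{ell}
\ell_{s,t}(z):=\ell_{s,t}(z,z)=\log\varphi_{s,t}'(z)=\int_s^tG_2(h_v,v)\,dv.
\end{equation}
We set $\ell_{s,t}:=0$ for $t<s$.

\begin{lemma}\label{lip}
Let $0<y\le1$, and let all complex variables have imaginary part at least $y$. Then $\ell_{s,t}(z_1,z_2)$ is Lipschitz in $(s,z_1,z_2)$ with constant $Cy^{-3}$, and $D^m\ell_{s,t}(z)$ is Lipschitz in $(s,z)$ with constant $Cy^{-m-3}$. Here $C$ depends only on $T$ and $m$.
\end{lemma}

\begin{proof}
By \eqref{clock} we have $|\ell_{s,t}|\le L(y)$. For $s\le v\le t$,
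$$\ell_{s,t}(z_1,z_2)=\ell_{s,v}(z_1,z_2)+\ell_{v,t}(\varphi_{s,v}(z_1),\varphi_{s,v}(z_2)),$$
where $|\ell_{s,v}|\le(v-s)/y^2$ and $|\varphi_{s,v}(z)-z|\le(v-s)/y$. Use these bounds with $y/2$ in place of $y$, and apply Cauchy's estimates.
\end{proof}

\begin{lemma}\label{smJ}
If $(\varphi_{s,t})$ is smooth of some order, then it is of Jordan type, and $\ell_{s,t}\to0$ uniformly on compact subsets of $\oH$ as $t-s\to0$.
\end{lemma}

\begin{proof}
Joint continuity and the convergence of $\ell_{s,t}$ hold inside $\UH$, and they extend to $\oH$ by equicontinuity. The trajectories of two given points of $\oH$ stay in a compact rectangle. For small $t-s$ we have $\Re\varphi_{s,t}'>0$ on this rectangle, so $\varphi_{s,t}$ is injective there. Subdividing the time interval, we see that the two trajectories never meet.
\end{proof}

Now let $\lambda\in C[0,T]$. We call the family \eqref{EF} with $\mu_t=\delta_0$ and $X_t=\lambda(T-t)$ the {\it reversed family} of $\lambda$. Running \eqref{LE} backwards gives
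\begin{equation}\label{rev}
f_t=\varphi_{T-t,T},\qquad f_{s,t}:=f_s^{-1}\circ f_t=\varphi_{T-t,T-s}\quad(s\le t).
\end{equation}
A trajectory starting at any $z\in\mathbb C$ with $|z|>\max|\lambda|+T+1$ stays at distance more than $1$ from the driver. So in this region the maps \eqref{rev} extend holomorphically across $\R$, their derivatives have logarithms bounded by $T$, and $f_{s,t}(z)=z-(t-s)/z+\dots$. Consequently, for a smooth reversed family, the $C^\beta$ bounds and the convergence in Lemma \ref{smJ} are uniform on all of $\oH$.

\begin{proposition}\label{peano}
If the reversed family of $\lambda$ is of Jordan type, then on $[0,T]$ the function $\lambda$ generates the Peano curve $\gamma(t):=f_t(\lambda(t))$, and the $\Omega_t$ are Jordan domains. If the family is smooth of some order, then assertion (iii) of Theorem \ref{main} also holds on $[0,T]$.
\end{proposition}

\begin{proof}
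Clearly $\gamma$ is continuous and $\gamma(t)\in\partial\Omega_t$. Let $z\in\UH$ have lifetime $v\le T$. Then $g_{t_n}(z)\to\lambda(v)$ for some sequence $t_n\uparrow v$, and so $z=f_{t_n}(g_{t_n}(z))\to\gamma(v)$. Thus
$$K_t\setminus K_s\subset\gamma((s,t]),\qquad K_t=\gamma([0,t])\cap\UH.$$
For $s<t$, the set $f_{s,t}(\UH)$ is a Jordan domain in the sphere. It differs from $\UH$ because of the expansion of $f_{s,t}$ at infinity, so it has a boundary point in $\UH$. By the Jordan curve theorem, $K_{s,t}:=\UH\setminus f_{s,t}(\UH)$ has interior points. Hence so does $K_t\setminus K_s=f_s(K_{s,t})$. It also follows that the times $v$ with $\gamma(v)\in\UH$ are dense, whence $\gamma([0,t])=\overline{K_t}$.

Suppose that the family is smooth, so that the maps \eqref{rev} are uniformly Lipschitz. Comparing $x\in\R$ with $x+i\sqrt{t-s}$ and using \eqref{triv}, we get $|f_{s,t}(x)-x|\le C\sqrt{t-s}$. Since $\gamma(t)=f_s(f_{s,t}(\lambda(t)))$, this proves the estimate for $\gamma$. It also shows that $K_{s,t}$ shrinks to $\lambda(s)$ as $t-s\to0$.

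For small $t-s$ the curve $f_{s,t}(\R)$ is a graph over $\R$. The expansion at infinity and Poisson's formula give $\int_\R\Im f_{s,t}\,dx=\pi(t-s)$. So the area of $K_{s,t}$ is
$$\int_\R\Im f_{s,t}\,\Re f_{s,t}'\,dx=(\pi+o(1))(t-s).$$
Therefore $K_t\setminus K_s$ has area $(\pi|f_s'(\lambda(s))|^2+o(1))(t-s)$, uniformly in $s$, and the area formula follows.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{brown}, given Theorem \ref{general}]
Fix $T\in\mathbb N$, and let $B=W$ in the case of Theorem \ref{brown}. The process $X_t:=c(B_{T-t}-B_T)$ has the law of $cB$ on $[0,T]$. Take $\mu_t:=\delta_{\psi(T-t)}$. Then the family \eqref{EF} is conjugate to the reversed family of $\lambda$ by a real translation. It remains to apply \eqref{rev}, Lemma \ref{smJ} and Proposition \ref{peano}.
\end{proof}

\section{Averaging along trajectories}\label{S3}

Let $\mathcal N$ denote a standard normal variable.

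\begin{lemma}\label{gauss}
Let $F$ be bounded and holomorphic on the closed lower half-plane. If $b\in\R$ and $0<\sigma\le v$, then
$$|\E F(b+v\mathcal N)|\le2\,\E|F(b+v\mathcal N-i\sigma)|.$$
\end{lemma}

\begin{proof}
Move the line of integration from $\R$ to $\R-i\sigma$. The modulus of the Gaussian density is multiplied by $\exp(\sigma^2/2v^2)<2$.
\end{proof}

In this section and the next, $X=cB^H$ with $H<1/2$, and $(\F_t)$ is the filtration of $X$. We recall the representation \cite{MV}
\begin{equation}\label{MVN}
B_t-B_s=c_H\int_\R\big((t-u)_+^{H-1/2}-(s-u)_+^{H-1/2}\big)\,dW_u.
\end{equation}
It shows that for $s<t$ the conditional law of $X_t$ given $\F_s$, which is Gaussian, has variance at least $\sigma(t-s)^2$. Here $\sigma(u):=c'u^H$ for some $c'>0$. This is the only property of $X$ used in these two sections, and it is preserved by shifts of time. We may therefore take the initial time to be $0$ and write
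$$h_t:=\varphi_{0,t}(z),\qquad \ell_t:=\ell_{0,t}(z),\qquad y:=\Im z.$$
All estimates hold with the same constants for any other initial time. Note that
\begin{equation}\label{sig}
\sqrt u\le C\sigma(u)\quad(0\le u\le T),\qquad\int_0^T\sigma(u)^{-2}\,du<\infty.
\end{equation}

\begin{proposition}\label{key}
Let $k\ge2$, $R\ge0$, $L\ge1$, $0<\theta\le1$ and $0<\delta\le T$. Let $S\le\tau\le\min(S+\delta,T)$ be stopping times, and let $a$ be an adapted absolutely continuous complex process. Suppose that
$$\int_S^\tau\rho_t\,dt\le L,\qquad\int_S^\tau|\dot a_t|\,dt\le1,\qquad |a_t|\le\theta\quad(S\le t<\tau).$$
Put
$$\Phi_t:=\mathbf 1_{\{S\le t<\tau\}}\,a_t\,G_k(h_t+iR,t),\qquad I:=\int_0^\delta(y+R+\sigma(u))^{-k}\,du.$$
Then, with $C$ depending only on $k$, $c$, $H$ and $T$:
\begin{itemize}
\item[(i)] for each $s$, $\big|\E\big[\int_s^T\Phi_t\,dt\,\big|\,\F_s\big]\big|\le CL^{3/2}I$ on the event $\{S\le s\}$;
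\item[(ii)] $\E\big[\,|\int_0^T\Phi_t\,dt|^2\,\big|\,\F_S\big]\le\Theta^2:=C\theta L^{5/2}I\,(y+R)^{2-k}$;
\item[(iii)] $\Prob\big[\sup_t|\int_0^t\Phi_v\,dv|\ge2n\Theta\,\big|\,\F_S\big]\le4^{-n}$ for all $n\in\mathbb N$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) Let $\Xi$ be bounded, $\F_s$-measurable and zero outside $\{S\le s<\tau\}$. We have to bound $\E[\Xi\int_s^{s'}\Phi_t\,dt]$, where $s':=\min(s+\delta,T)$. For $\eps>0$ put
$$\tilde a_v:=a_{v\wedge\tau}\,\big(1-(v-\tau)_+/\eps\big)_+,\qquad \zeta_v:=h_{v\wedge\tau}+iR.$$
These processes are adapted and absolutely continuous. On $\{\Xi\ne0\}$ the variation of $\tilde a$ over $[s,s']$ is at most $2$. On the same event, $\tilde a_tG_k(\zeta_t,t)\to\Phi_t$ boundedly for $t\in[s,s']\setminus\{\tau\}$ as $\eps\to0$. We have
$$\tilde a_tG_k(\zeta_t,t)=\tilde a_sG_k(\zeta_s,t)+\int_s^t\dot{\tilde a}_v\,G_k(\zeta_v,t)\,dv+k\int_s^t\tilde a_v\dot\zeta_v\,G_{k+1}(\zeta_v,t)\,dv.$$
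Multiply by $\Xi$, integrate over $t\in[s,s']$ and take expectations. By Fubini's theorem we may condition on $\F_s$ in the first term and on $\F_v$ in the other two. With $\mathcal K(u):=(y+R+\sigma(u))^{-k}$, Lemma \ref{gauss} gives
\begin{align*}
\big|\E[G_k(\zeta_v,t)\,|\,\F_v]\big|&\le2\mathcal K(t-v),\\
\big|\E[G_{k+1}(\zeta_v,t)\,|\,\F_v]\big|&\le2\mathcal K(t-v)\,\E[q_{v,t}\,|\,\F_v],
\end{align*}
where
$$q_{v,t}:=\int\frac{\mu_t(d\xi)}{|\xi+X_t-\zeta_v-i\sigma(t-v)|}.$$
So the first two terms contribute at most $6I\,\E|\Xi|$.

In the third term only $v<\tau$ matters, and there $|\dot\zeta_v|\le\sqrt{\rho_v}$. Suppose first that $t\le\tau$. By \eqref{triv} and \eqref{sig},
$$|h_t-h_v|\le\sqrt{L(t-v)}\le C\sqrt L\,\sigma(t-v).$$
The denominator in $q_{v,t}$ is at least $\sigma(t-v)$, so
$$|\xi+X_t-h_t|\le|\xi+X_t-h_t-iR-i\sigma(t-v)|\le C\sqrt L\,|\xi+X_t-\zeta_v-i\sigma(t-v)|.$$
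Thus $q_{v,t}\le w_t:=C\sqrt{L\rho_t}$. If $t>\tau$, then $q_{v,t}\le w_t:=1/\sigma(t-\tau)$. By \eqref{sig}, $\int_s^{s'}w_t^2\,dt\le CL^2$. Young's convolution inequality now yields, for each sample path in $\{\Xi\neq0\}$,
$$\int_s^\tau\sqrt{\rho_v}\int_v^{s'}\mathcal K(t-v)\,w_t\,dt\,dv\le\sqrt L\cdot I\cdot CL.$$
Hence the third term contributes at most $CL^{3/2}I\,\E|\Xi|$. Letting $\eps\to0$ proves (i).

(ii) Write $|\int_0^T\Phi_t\,dt|^2=2\Re\int_0^T\overline{\Phi_s}\int_s^T\Phi_t\,dt\,ds$. For $E\in\F_S$, the variable $\mathbf 1_E\overline{\Phi_s}$ is $\F_s$-measurable and vanishes outside $\{S\le s\}$. So (ii) follows from (i) and from the bound $\int_0^T|\Phi_s|\,ds\le\theta L(y+R)^{2-k}$ given by \eqref{triv}.

(iii) Let $S_0:=S$. Let $S_{j+1}$ be the first $t\in[S_j,\tau]$ with $|\int_{S_j}^t\Phi_v\,dv|=2\Theta$, or $\tau$ if there is none. By (ii) for the pair $S_j\le S_{j+1}$, the conditional probability given $\F_{S_j}$ that such a $t$ exists is at most $1/4$. On the event in (iii), it exists for $j=0,\dots,n-1$.
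\end{proof}

\section{Fractional noise and smooth evolution families}\label{S4}

\subsection{Estimates for the derivatives}
Put $\alpha:=1/(2H)-1>0$. For a process $a$ on $[0,T]$, let $a^*:=\sup_t|a_t|$ and let $\TV(a)$ be its total variation. For random variables $\Xi=\Xi(z)$ we write $\Xi\prec y^b$ if
$$\|\Xi\|_{L^p}\le C_{p,\eps}\,y^{b-\eps}\qquad\text{for all }p\ge1,\ \eps>0,$$
uniformly in $z$ with $0<y\le1$. By H\"older's inequality, such relations can be multiplied. Also $L(y)\prec1$.

For $m\ge1$, differentiating \eqref{ell} by Fa\`a di Bruno's formula gives
\begin{equation}\label{faa}
y^mD^m\ell_t=\sum_{j=1}^m(j+1)!\,J_j(t),\qquad J_j(t):=y^j\int_0^tb_j(v)\,G_{j+2}(h_v,v)\,dv.
\end{equation}
Here $b_j$ is a fixed linear combination of products of $j$ factors $y^{n_l-1}D^{n_l}h$, with $n_l\ge1$ and $n_1+\dots+n_j=m$. In particular, $b_m=(h')^m$.

\begin{proposition}\label{der}
For every $m\ge1$ we have $y^m(D^m\ell)^*\prec y^{\min(m,\alpha)}$. Moreover, there are an integer $m>2\alpha+1$ and a number $\alpha_1>\alpha$ such that, for this $m$, $J_j^*\prec y^{\alpha_1}$ for all $j<m$.
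\end{proposition}

\begin{proof}
The proof has four steps.

\Step1{$(h')^*\prec1$. Consequently $b_j^*\prec1$ and $\TV(b_j)\prec1$.}

Fix $p$ and $\eps$, and let $\delta>0$ be small. Put $S_0:=0$. Let $S_{n+1}$ be the minimum of $T$, of $S_n+\delta$ and of the first $t$ with $\int_{S_n}^t\rho_v\,dv=1$. By \eqref{clock}, $S_n=T$ for $n\ge L(y)+T/\delta+1$.

Let $Q_n$ be the maximum of $|\ell_t-\ell_{S_n}|$ on $[S_n,S_{n+1}]$. Then $Q_n\le1$. Apply Proposition \ref{key}(iii) with $k=2$, $R=0$, $L=\theta=1$ and $a\equiv1$. It gives $\E[Q_n|\F_{S_n}]\le C\delta^{1/2-H}$. For $\delta$ small in terms of $p$ and $\eps$, it follows that
$$\E[e^{pQ_n}|\F_{S_n}]\le1+Ce^p\delta^{1/2-H}\le e^\eps.$$
Hence $\E\exp(p\ell^*)\le\exp\big(\eps(L(y)+T/\delta+2)\big)\le Cy^{-\eps}$, and so $(h')^*\prec1$.

The time derivative of $h_t'$ is $G_2(h_t,t)h_t'$. Thus $\TV(h')\le L(y)(h')^*\prec1$. Cauchy's formula on the circle of radius $y/2$ about $z$ shows that the supremum and the total variation of $y^{n-1}D^nh$ are $\prec1$ for each $n\ge1$. This gives the assertion about $b_j$.

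\Step2{If $q\ge0$ and $b_j^*\prec y^q$, then for every $\delta\in(0,1)$,}
\begin{equation}\label{J}
J_j^*\prec y^{\min\{q/2+\alpha(1-\delta),\ q+\delta j\}}.
\end{equation}

Fix an integer $k>\max(j+2,1/H)$. For $\Im w<0$, the integral $\int_0^\infty R^{k-j-3}(w-iR)^{-k}dR$ is a non-zero constant multiple of $w^{-j-2}$. Hence
$$J_j(t)=C_{j,k}\,y^j\int_0^\infty R^{k-j-3}A^R_t\,dR,\qquad A_t^R:=\int_0^tb_j(v)\,G_k(h_v+iR,v)\,dv.$$
By \eqref{clock} and \eqref{triv},
\begin{equation}\label{AR}
(A^R)^*\le b_j^*\,L(y)\,(y+R)^{2-k}.
\end{equation}
So the range $R\ge R_0:=y^{1-\delta}$ contributes at most $Cb_j^*L(y)(y/R_0)^j\prec y^{q+\delta j}$.

For $R\le R_0$ we apply Proposition \ref{key} on the whole time interval, with $S=0$, $L=L(y)$, $\theta=y^q$ and $a=y^\eps b_j$. We let $\tau$ be the first time when $|a|\ge\theta$ or the variation of $a$ reaches $1$, or $T$ if this does not happen. Since $k>1/H$, we have $I\le C(y+R)^{1/H-k}$, and therefore
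$$\Theta\le CL(y)^{5/4}y^{q/2}(y+R)^{\alpha+2-k}.$$
By Step 1, the hypothesis and Markov's inequality, $\Prob[\tau<T]=O(y^n)$ for every $n$. We use \eqref{AR} on this event and Proposition \ref{key}(iii) on its complement. This gives
$$\|(A^R)^*\|_{L^p}\le Cy^{q/2-2\eps}(y+R)^{\alpha+2-k}$$
uniformly in $R\le R_0$. Finally, $y^j\int_0^{R_0}(y+R)^{\alpha-j-1}dR\le(2R_0)^\alpha$. Now \eqref{J} follows from Minkowski's inequality.

\Step3{Proof of the first assertion.}

For $0\le\beta\le\alpha$, let $P(\beta)$ be the statement that $y^m(D^m\ell)^*\prec y^{\min(m,\beta)}$ for all $m\ge1$. Since $|\ell|\le L(y)$, Cauchy's estimates give $P(0)$.

Assume $P(\beta)$. As $h'=e^\ell$ and $\min(\cdot,\beta)$ is subadditive, Step 1 gives $y^{n-1}(D^nh)^*\prec y^{\min(n-1,\beta)}$. Hence
\begin{equation}\label{b}
b_j^*\prec y^{\min(m-j,\beta)}.
\end{equation}
Fix $\delta\in(0,1)$ and let $m\ge\alpha+(\alpha+1)/\delta$. Each $j$ then satisfies
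\begin{equation}\label{alt}
m-j\ge\alpha\qquad\text{or}\qquad\delta j\ge\alpha+1.
\end{equation}
Use \eqref{J} with $q=\beta$ in the first case and with $q=0$ in the second. By \eqref{faa}, we obtain $y^m(D^m\ell)^*\prec y^{\beta'}$, where
$$\beta':=\min\{\alpha(1-\delta),\ \beta+\delta\}.$$
Repeated integration along the vertical segment from $z$ to $\Re z+i$ gives the corresponding bounds for all smaller $m$. So $P(\beta')$ holds. After finitely many repetitions we reach $P(\alpha(1-\delta))$. Since $\delta$ is arbitrary, $P(\alpha)$ follows.

\Step4{Proof of the second assertion.}

Put $q_0:=\min(1,\alpha)$ and $\delta:=q_0/(4\alpha)\le1/4$, and fix $m\ge\alpha+(\alpha+1)/\delta$. For $j<m$, \eqref{b} allows us to take $q=\min(m-j,\alpha)\ge q_0$ in \eqref{J}. The first exponent there is at least $\alpha+q_0/4$. By \eqref{alt}, the second is at least $\alpha+\delta$.
\end{proof}

\subsection{Proof of Theorem \ref{general}(a)}
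Fix a non-integer $\beta\in(0,\alpha)$, an integer $m>\alpha$ and $M>0$. By Proposition \ref{der}, for each $s$ and $z$ the probability that $\sup_t|D^m\ell_{s,t}(z)|>(\Im z)^{\beta-m}$ is $O((\Im z)^n)$ for every $n$.

For $y=2^{-l}$, take a net of mesh $y^{m+3}$ in the set of $(s,z)$ with $0\le s\le T$, $|\Re z|\le M$ and $y\le\Im z\le2y$. Its cardinality is bounded by a fixed power of $1/y$. By the Borel--Cantelli lemma and Lemma \ref{lip}, almost surely there is $C<\infty$ such that
\begin{equation}\label{HL}
|D^m\ell_{s,t}(z)|\le C(\Im z)^{\beta-m}
\end{equation}
whenever $0\le s\le t\le T$, $|\Re z|\le M$ and $0<\Im z\le1$. All derivatives of $\ell_{s,t}$ are uniformly bounded for $\Im z\ge1$. By the classical Hardy--Littlewood criterion, \eqref{HL} gives a uniform $C^\beta$ bound up to the real line. \qed

\section{Brownian noise and Jordan domains}\label{S5}

Here we prove Theorem \ref{general}(b). The integral in \eqref{sig} now diverges, and we replace Proposition \ref{key} by an explicit supermartingale. Put $\nu:=c^2$. In this section $C$ denotes absolute constants, while $C'$ may depend on $\nu$ and $T$.

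Let $0<y\le1$ and $\Im z_1,\Im z_2\ge y$. Again we take the initial time to be $0$, and write $\ell_t:=\ell_{0,t}(z_1,z_2)$. Put $Z_t^j:=\varphi_{0,t}(z_j)-cW_t$ and
$$\rho_t:=\sum_{j=1}^2\int|\xi-Z_t^j|^{-2}\mu_t(d\xi).$$
Then $\int_0^T\rho_t\,dt\le2L(y)$, and the drift of $Z^j$ has modulus at most $\sqrt{\rho_t}$.

\Step1{Three auxiliary functions.}

For $\zeta_1,\zeta_2\in\UH$ and $t\le v\le T$, write $d_j:=|\xi-\zeta_j|^2+2\nu(v-t)$ and $\sigma:=\sqrt{\nu(v-t)}$. Define the following non-random functions of $(t,\zeta_1,\zeta_2)$:
\begin{gather*}
U:=\int_t^T\!\!\int\E\,\frac1{(\xi+\sigma\mathcal N-\zeta_1)(\xi+\sigma\mathcal N-\zeta_2)}\,\mu_v(d\xi)\,dv,\\
V:=\sum_j\int_t^T\!\!\int d_j^{-1}\mu_v(d\xi)\,dv,\qquad Q:=\nu\sum_j\int_t^T\!\!\int d_j^{-2}\mu_v(d\xi)\,dv.
\end{gather*}
Let $\partial$ be the derivative under simultaneous real translation of $\zeta_1$ and $\zeta_2$, and let $\mathcal L:=\partial_t+\frac\nu2\partial^2$. The integrand of $U$ is annihilated by $\mathcal L$, while
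$$\mathcal Ld_j^{-1}=\nu d_j^{-2}+4\nu(\xi-\Re\zeta_j)^2d_j^{-3}.$$
Therefore, at the point $(t,Z_t^1,Z_t^2)$,
\begin{equation}\label{gen}
\mathcal LU=-\dot\ell_t,\qquad\mathcal LV\ge Q-\rho_t.
\end{equation}

We claim that for $\Im\zeta_j\ge y$,
\begin{equation}\label{UV}
|U|\le CV\le\frac C\nu\log\Big(1+\frac{2\nu T}{y^2}\Big),\qquad|\nabla U|+|\nabla V|\le\frac C\nu\sqrt Q,
\end{equation}
where $\nabla$ is the gradient in $(\zeta_1,\zeta_2)$. Indeed,
$$\sqrt{d_j/2}\le|\xi-\zeta_j-i\sigma|\le(1+|\mathcal N|)\,|\xi+\sigma\mathcal N-\zeta_j-i\sigma|.$$
By Lemma \ref{gauss}, the integrand of $U$ is thus at most $C\sum_jd_j^{-1}$ in modulus. This gives the first part of \eqref{UV}. In the same way, the gradients of the integrands of $U$ and $V$ are at most $C\sum_jd_j^{-3/2}$. For any $b>0$,
$$d_j^{-3/2}\le b^{-1}d_j^{-2}+\min\big\{b,(2\nu(v-t))^{-1/2}\big\}^3.$$
Integrating and summing over $j$, we get at most $Q/(\nu b)+3b/\nu$. The choice $b=\sqrt Q$ proves the claim.

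\Step2{If $\nu$ exceeds an absolute constant, then with probability at least $1-2y^{16}$,}
\begin{equation}\label{third}
\sup_t|\Re\ell_t|\le\tfrac13\log(1/y)+C'.
\end{equation}

For either choice of sign put
$$M_t:=\pm63\,\Re(\ell_t+U)-V-2\int_0^t\rho_v\,dv,$$
with $U$ and $V$ evaluated at $(t,Z_t^1,Z_t^2)$. For $\Im\zeta_j\ge y$, both $U$ and $V$ are indefinite integrals in $t$ of functions that are bounded together with each of their spatial derivatives. So It\^o's formula applies. By \eqref{gen} and \eqref{UV}, the drift of $M$ plus half the rate of its quadratic variation is at most
$$-\rho_t-Q+\frac C\nu\sqrt{Q\rho_t}+\frac C\nu Q.$$
This is non-positive if $\nu$ exceeds an absolute constant. Then $e^M$ is a positive supermartingale, and
$$\Prob\big[\sup\nolimits_t(M_t-M_0)>16\log(1/y)\big]\le y^{16}.$$
On the other hand, by \eqref{clock} and \eqref{UV},
$$\pm63\,\Re\ell_t\le M_t-M_0+(4+C/\nu)\log(1/y)+C'.$$
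For $\nu\ge C$ this proves \eqref{third}.

\Step3{Conclusion.}

Fix $n\in\mathbb N$. For $y=2^{-l}$, take a net of mesh $y^3$ in the set of $(s,z_1,z_2)$ with $0\le s\le T$, $|\Re z_j|\le n$ and $y\le\Im z_j\le1$. It has $O(y^{-15})$ points. By Step 2, the Borel--Cantelli lemma and Lemma \ref{lip}, almost surely there is $A<\infty$ such that
$$A^{-1}y^{1/3}\le\left|\frac{\varphi_{s,t}(x_1+iy)-\varphi_{s,t}(x_2+iy)}{x_1-x_2}\right|\le Ay^{-1/3}$$
for all $s\le t$, all $y\in(0,1]$ and all distinct $x_1,x_2\in[-n,n]$.

The upper bound gives $|\varphi'_{s,t}(x+iy)|\le Ay^{-1/3}$. Hence the family extends to $\oH$, jointly continuously, and
$$|\varphi_{s,t}(x+iy)-\varphi_{s,t}(x)|\le2Ay^{2/3}.$$
Comparing this with the lower bound for small $y$, we see that $\varphi_{s,t}(x_1)\ne\varphi_{s,t}(x_2)$. Since $\varphi_{s,t}$ is univalent in $\UH$, it is injective on $\oH$. \qed

\section{Sharpness of the exponent}\label{S6}

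In this section $\mu_t=\delta_0$ and $X=cB^H$ with $H<1/2$. We keep the notation of Section \ref{S4}, and fix $m$ and $\alpha_1$ as in the second assertion of Proposition \ref{der}. The leading term $J_m$ in \eqref{faa} is close to a martingale. We bound the quadratic variation of this martingale from below by counting the occasions on which the driver lingers under the trajectory.

\begin{lemma}\label{slow}
Let $\eps>0$. Call an integer $j\ge0$ slow if $|B_t-B_j|\le\eps$ for all $t\in[j,j+1]$. The probability that none of $n$ given consecutive integers is slow is $O(n^{-p})$ for every $p$.
\end{lemma}

\begin{proof}
Let $d:=\lfloor\sqrt n\rfloor$. For $t\in[j,j+1]$, split the integral \eqref{MVN} for $B_t-B_j$ into a remote part, $u<j+1-d$, and a recent part, $u\geq j+1-d$. The remote part vanishes at $t=j$, and its derivative in $t$ is Gaussian with variance $O(d^{2H-2})$. So its modulus exceeds $\eps/4$ somewhere on $[j,j+1]$ with probability $O(d^{-p})$ for every $p$.

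A centred Gaussian measure charges every ball about the origin, so $\Prob[\sup_{[0,1]}|B|\le\eps/4]>0$. Hence, for large $d$, the recent part is bounded by $\eps/2$ with probability at least some $p_0>0$. The recent parts for $d$ integers spaced $d$ apart are independent. The probability in question is therefore at most $(1-p_0)^d+O(d^{1-p})$ for every $p$.
\end{proof}

\begin{proposition}\label{lower}
For every $T>0$ and $\beta_0>\alpha$, almost surely
$$\sup\big\{y^{m-\beta_0}|D^m\ell_t(x+iy)|:\ 0\le t\le T,\ x\in\R,\ 0<y\le1\big\}=\infty.$$
\end{proposition}

\begin{proof}
Fix numbers $\beta$, $\vartheta$ and $\eta$ with
$$\alpha<\beta<\min(\beta_0,2\alpha,\alpha_1),\quad 0<\vartheta<\min(1,\alpha),\quad 0<\eta<\min\Big(2(\beta-\alpha),\frac\vartheta{1+\vartheta}\Big).$$
Let $y\to0$ along powers of $2$. For $z=x+iy$, let $\tau$ be the first time when $\Im h_t=ey$ or $|\ell_t|=1$, or $T$ if there is none. Put
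$$A_t:=J_m(t\wedge\tau)=y^m\int_0^{t\wedge\tau}\frac{(h_v')^m}{(X_v-h_v)^{m+2}}\,dv.$$
Apply Proposition \ref{key}(i) with $k=m+2>1/H$, $R=0$, $L=1$, and with $a$ a constant multiple of $(h')^m$. It gives
\begin{equation}\label{corr}
\big|\E[A_T|\F_s]-A_s\big|\le u:=C_1y^{2\alpha}\qquad\text{for each }s.
\end{equation}
Let $t_j:=j\Lambda y^{1/H}$, where the constant $\Lambda$ will be chosen in Step 3. Let $N(z)$ be the number of $j$ with $|A_{t_{j+1}}-A_{t_j}|\ge3u$. Let $E(z)$ be the event that $y^m(D^m\ell)^*\le y^\beta$ at the point $z$.

\Step1{Almost surely, for every $n\in\mathbb N$,}
\begin{equation}\label{up}
y^{2\alpha-\eta}\int_{-n}^nN(x+iy)\,\mathbf 1_{E(x+iy)}\,dx\to0.
\end{equation}

By \eqref{corr}, the martingale $M_j:=\E[A_T|\F_{t_j}]$ has increments $O(y^{2\alpha})$, and at least $N(z)$ of them have modulus at least $u$. Stop it when its modulus first exceeds $2y^\beta+u$. The stopped martingale is $O(y^\beta)$, so the expected sum of its squared increments is $O(y^{2\beta})$. If $A^*\le2y^\beta$, it is never stopped.

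By \eqref{faa} and Proposition \ref{der}, $E(z)$ implies $A^*\le2y^\beta$ outside an event of probability $O(y^p)$ for every $p$. Also $N(z)=O(y^{-1/H})$. Thus
$$\E[N(z)\mathbf 1_{E(z)}]=O(y^{2\beta-4\alpha}).$$
Since $\eta<2(\beta-\alpha)$, the expectations of the quantities in \eqref{up} are summable over $y$. This proves \eqref{up}.

\smallskip
Put $\Delta:=y^{1/H-\eta}$ and $\eps:=1/(10(m+2))$. Call $[t_j,t_{j+1}]$ a {\it slow block} if $|X_t-X_{t_j}|\le\eps y$ on it. By self-similarity, Lemma \ref{slow} and the Borel--Cantelli lemma, almost surely for small $y$ every subinterval of $[0,T]$ of length $\Delta$ contains a slow block. Since $X$ is H\"older continuous of every order less than $H$, its oscillation on such an interval is at most $y^{1-\eta}$ for small $y$.

Fix a sample path with these properties, for which \eqref{up} and the conclusion of Theorem \ref{general}(a) also hold. The family is a reversed family, so its bounds are uniform on $\oH$. By Lemma \ref{smJ} we can choose $T'\in(0,T/2)$ such that $|\ell_t|\le1/(10m)$ on $\oH$ for $t\le2T'$. For these $t$ we have $\Re h_t'\ge1/2$ and $|h_t'|\le2$. Since $\int_\R\Im h_{T'}\,dx=\pi T'$, there is a compact interval $\mathcal J\subset\R$ of positive length on which $\Im h_{T'}>0$.

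\Step2{Let $\mathcal T$ be the set of $t\le T'$ for which some $x\in\mathcal J$ satisfies
\begin{equation}\label{near}
\Im h_t(x+iy)\le2y,\qquad|h_t(x+iy)-X_t|\le10y.
\end{equation}
Then $\mathcal T$ has measure at least $|\mathcal J|\,y/160$ for small $y$.}

Let $x\in\mathcal J$, and write $Z_t:=h_t(x+iy)-X_t$ and $Y_t:=\Im Z_t$. For small $y$, the function $Y$ reaches $2y$ at some time $t'<T'$. Since $2Y^2/|Z|^4=|Z|^{-2}-\Re Z^{-2}$,
$$\int_0^{t'}\frac{2Y_t^2}{|Z_t|^4}\,dt=\log2-\Re\ell_{t'}\ge0.59.$$
The times with $|Z_t|>10y$ contribute at most $0.08\log2$, and the integrand is at most $2/y^2$. So \eqref{near} holds on a set of times of measure at least $y^2/4$. For fixed $t$, the points $x$ satisfying \eqref{near} lie in an interval of length $40y$. The claim follows from Fubini's theorem.

\Step3{Conclusion.}

Let $t\in\mathcal T$, and let $x_1\in\mathcal J$ satisfy \eqref{near}. Take a slow block $[t_j,t_{j+1}]\subset[t,t+\Delta]$, and define $x_0$ by $\Re h_t(x_0+iy)=X_{t_j}$. Then $|x_0-x_1|=O(y^{1-\eta})$.

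The function $w(x):=\Im h_t(x+iy)$ is positive, and $w'$ is $\vartheta$-H\"older uniformly in $t$ and $y$. Thus
$$0\le w(x_1\pm d)\le2y\pm w'(x_1)\,d+Cd^{1+\vartheta}\qquad(d>0).$$
Taking $d=y^{1/(1+\vartheta)}$ gives $w'(x_1)=O(y^{\vartheta/(1+\vartheta)})$. By the choice of $\eta$, it follows that $w(x)\le2y+o(y)$ for $|x-x_0|\le\eps y$.

During $[t,t+\Delta]$ the trajectories move by at most $\Delta/y=y^{1+2\alpha-\eta}=o(y)$. So for small $y$, for $|x-x_0|\le\eps y$ and for $v\in[t_j,t_{j+1}]$,
$$y\le\Im h_v(x+iy)<ey,\qquad|\Re h_v(x+iy)-X_v|\le4\eps y.$$
In particular, $t_{j+1}\le\tau$. On the block, the argument of the integrand of $A$ stays within $1/10+4\eps(m+2)=1/2$ of a constant. Hence
$$|A_{t_{j+1}}-A_{t_j}|\ge c_m\,\Lambda y^{1/H-2}=c_m\,\Lambda y^{2\alpha},$$
where $c_m>0$ depends only on $m$. We choose $\Lambda:=3C_1/c_m$. Then this block is counted in $N(x+iy)$ whenever $|x-x_0|\le\eps y$.

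By Step 2, $\mathcal T$ contains at least $|\mathcal J|\,y/(320\Delta)$ points at mutual distances greater than $\Delta$. They give distinct blocks. So if $\mathcal J\subset(-n,n)$, then for all small $y$,
$$\int_{-n}^nN(x+iy)\,dx\ge\frac{\eps|\mathcal J|\,y^2}{160\,\Delta}=\frac{\eps|\mathcal J|}{160}\,y^{\eta-2\alpha}.$$
If the supremum in the proposition were finite, $E(x+iy)$ would hold for all $x$ and all small $y$. This would contradict \eqref{up}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $\beta\in(\alpha,\alpha+1)$ be rational and not an integer, and let $n\in\mathbb N$. Let $F_{\beta,n}$ be the set of $t\ge0$ for which $\log f_t'$ has norm at most $n$ in $C^\beta(\oH)$. This set is closed.

Suppose that $F_{\beta,n}$ contains an interval $[t',t'']$ with rational endpoints $t'<t''$. For $s\in[t',t'']$ we have
$$\log f_{s,t''}'=\log f_{t''}'-(\log f_s')\circ f_{s,t''}.$$
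By Theorem \ref{general}(a), the functions $f_{s,t''}'$ are uniformly bounded. If $\beta>1$, they are also uniformly bounded in $C^{\beta-1}(\oH)$, because $\beta-1<\alpha$. So the right-hand side is bounded in $C^\beta(\oH)$. Since $m>\beta$, Cauchy's estimates give
$$|D^m\log f_{s,t''}'(z)|\le C(\Im z)^{\beta-m}\qquad(t'\le s\le t'').$$
Up to conjugation by a real translation, $f_{t''-t,t''}$ is the map $h_t$ driven by $c(B_{t''-t}-B_{t''})$. By Proposition \ref{lower}, the last bound has probability zero.

Hence almost surely all the sets $F_{\beta,n}$ are nowhere dense. If $\partial\Omega_t$ is of class $C^r$ for some $r>1+\alpha$, then $t$ lies in one of them, by the Kellogg--Warschawski theorem \cite[Theorems 3.5 and 3.6]{Pom}.
\end{proof}

\section{Typical driving functions}\label{S7}

\begin{proof}[Proof of Corollary \ref{prev}]
For a non-integer $\beta>0$, let $\mathcal S_\beta$ be the set of $\lambda\in C[0,T]$ whose reversed family is smooth of order $\beta$. Membership is equivalent to the bound \eqref{HL} on the whole strip $0<\Im z\le1$, for a fixed $m>\beta$ and some $C$. For $z\in\UH$, the number $D^m\ell_{s,t}(z)$ depends continuously on $\lambda$. So $\mathcal S_\beta$ is an $F_\sigma$ set, and $\mathcal S:=\bigcap_{n\in\mathbb N}\mathcal S_{n+1/2}$ is Borel. By Lemma \ref{smJ} and Proposition \ref{peano}, every element of $\mathcal S$ has the properties required in the first assertion.

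Let $B^{(n)}$, $n\ge3$, be independent fractional Brownian motions of index $1/n$. Choose $c_n>0$ so small that $Y:=\sum_nc_nB^{(n)}$ converges almost surely in $C[0,T]$. Let $\psi\in C[0,T]$. For each $n$, condition on all the other summands and apply Theorem \ref{general}(a) as at the end of Section \ref{S2}. This shows that $\psi+Y\in\mathcal S$ almost surely. So the law of $Y$, conditioned on a compact set of positive probability, gives full measure to every translate of $\mathcal S$.

In $C^\theta[0,T]$, take instead $Y:=B^H$ with $\theta<H<1/2$, and use $\mathcal S_\beta$ with $\beta<1/(2H)-1$. Condition $Y$ on a closed ball of $C^{\theta'}[0,T]$ of positive probability, where $\theta<\theta'<H$. Such a ball is compact in $C^\theta[0,T]$, and the same argument applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BM} J. Bochi and P. H. Milet, {\it Peano curves with smooth footprints}, Monatsh. Math. {\bf180} (2016).

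\bibitem{BG} O. Butkovsky and S. Gallay, {\it Weak existence for SDEs with singular drifts and fractional Brownian or L\'evy noises beyond the subcritical regime}, arXiv preprint (2023).

\bibitem{CG} R. Catellier and M. Gubinelli, {\it Averaging along irregular curves and regularisation of ODEs}, Stochastic Process. Appl. {\bf126} (2016).

\bibitem{CDG} M. D. Contreras, S. D\'\i az-Madrigal and P. Gumenyuk, {\it Geometry behind chordal Loewner chains}, Complex Anal. Oper. Theory {\bf4} (2010).

\bibitem{Davie} A. M. Davie, {\it Uniqueness of solutions of stochastic differential equations}, Int. Math. Res. Not. (2007).

\bibitem{FGP} F. Flandoli, M. Gubinelli and E. Priola, {\it Well-posedness of the transport equation by stochastic perturbation}, Invent. Math. {\bf180} (2010).

\bibitem{GG} L. Galeati and M. Gubinelli, {\it Noiseless regularisation by noise}, Rev. Mat. Iberoam. {\bf38} (2022).

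\bibitem{GN} M. Ghasemi Nezhadhaghighi, {\it Fractional stochastic Loewner evolution and scaling curves}, arXiv:2106.05869.

\bibitem{GB} V. V. Goryainov and I. Ba, {\it Semigroup of conformal mappings of the upper half-plane into itself with hydrodynamic normalization at infinity}, Ukrainian Math. J. {\bf44} (1992).

\bibitem{HP} F. A. Harang and N. Perkowski, {\it $C^\infty$-regularization of ODEs perturbed by noise}, Stoch. Dyn. {\bf21} (2021).

\bibitem{HSY} B. R. Hunt, T. Sauer and J. A. Yorke, {\it Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces}, Bull. Amer. Math. Soc. {\bf27} (1992).

\bibitem{LSW} G. F. Lawler, O. Schramm and W. Werner, {\it Conformal invariance of planar loop-erased random walks and uniform spanning trees}, Ann. Probab. {\bf32} (2004).

\bibitem{Le} K. L\^e, {\it A stochastic sewing lemma and applications}, Electron. J. Probab. {\bf25} (2020).

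\bibitem{Lind1} J. Lind, {\it A sharp condition for the Loewner equation to generate slits}, Ann. Acad. Sci. Fenn. Math. {\bf30} (2005).

\bibitem{Lind2} J. Lind, {\it Tangential Loewner hulls}, arXiv:1909.01151.

\bibitem{LR} J. Lind and S. Rohde, {\it Spacefilling curves and phases of the Loewner equation}, Indiana Univ. Math. J. {\bf61} (2012).

\bibitem{MV} B. B. Mandelbrot and J. W. Van Ness, {\it Fractional Brownian motions, fractional noises and applications}, SIAM Rev. {\bf10} (1968).

\bibitem{MR} D. E. Marshall and S. Rohde, {\it The Loewner differential equation and slit mappings}, J. Amer. Math. Soc. {\bf18} (2005).

\bibitem{PS} E. Peltola and A. Schreuder, {\it On the geometry of locally growing Loewner chains}, arXiv:2607.01142.

\bibitem{Pom} Ch. Pommerenke, {\it Boundary Behaviour of Conformal Maps}, Springer, Berlin, 1992.

\bibitem{RS} S. Rohde and O. Schramm, {\it Basic properties of SLE}, Ann. of Math. (2) {\bf161} (2005).

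\end{thebibliography}

\end{document}
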